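\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincoro}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\SP}{\mathtt{SP}_{\Z}}
\newcommand{\cG}{\mathcal G}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rk}{\operatorname{rk}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title{New exponents for sums and products along a matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alon, Angel, Benjamini and Lubetzky conjectured that $n$ disjoint pairs of integers always determine $n^{1-o(1)}$ distinct sums or distinct products. We disprove this by constructing $n$ disjoint pairs with $O(n^{6/7})$ sums and products.

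In the other direction, we show that Vojta's conjecture forces $n^{3/4-o(1)}$ sums or products along any graph with $n$ edges. The same bound holds unconditionally for rational labels of polynomial height. Under the weaker Bombieri--Lang conjecture we obtain $n^{2/3-o(1)}$, where the best previous bound was $n^{3/5}$. This last result follows from an estimate with the optimal exponent: under Bombieri--Lang, at most $m^{3/2+o(1)}$ pairs from two $m$-element sets add up to a square.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Sums and products along a graph}
Label the vertices of a graph $G=(V,E)$ by distinct integers $a_v$, and put
\[
S=\{a_u+a_v: uv\in E\},\qquad P=\{a_ua_v: uv\in E\}.
\]
Let $\SP(G)$ be the minimum of $\max\{|S|,|P|\}$ over all labelings. Allowing rational labels changes nothing, since denominators can be cleared. The problem of estimating this quantity goes back to Erd\H{o}s and Szemer\'edi \cite{ES}, whose sum-product conjecture is the case of a complete graph. (Over the reals, that conjecture was recently disproved in \cite{BSSZ}.) An edge is determined by its sum and product, so $\sqrt{|E|}\le\SP(G)\le|E|$.

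Alon, Angel, Benjamini and Lubetzky \cite{AABL} studied the matching $M$ with $n$ edges. They proved that
\begin{equation}\label{eq-aabl}
\SP(M)=O\big(\SP(K_n)/\sqrt n\big)\qquad\text{and}\qquad \SP(M)\le n/(\log n)^{c}
\end{equation}
for some $c>0$, and conjectured that $\SP(M)=n^{1-o(1)}$. This is the matching case of a question of Erd\H{o}s, which Chang \cite{Chang} related to Rudin's problems on squares \cite{Rudin}. Later, Alon, Ruzsa and Solymosi \cite{ARS1,ARS2} found graphs with $\SP(G)\le|E|^{4/5+o(1)}$. Their examples give $n$ distinct pairs with $n^{4/5+o(1)}$ sums and products, but each number occurs in many of the pairs. For disjoint pairs we know of no improvement on \eqref{eq-aabl}. Our first result disproves the conjecture.

\begin{maintheorem}\label{thm-upper}
Let $M$ be a matching with $n$ edges. Then $\SP(M)\le(4+o(1))\,n^{6/7}$.
\end{maintheorem}

In particular, no lower bound for matchings, inserted in \eqref{eq-aabl}, can give an exponent above $19/14$ for $\SP(K_n)$.

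\subsection{Lower bounds}
To our knowledge, every lower bound of the form $\SP(M)\ge n^{1/2+c}$ is conditional. We use two standard hypotheses. In both, $Y$ is any smooth projective variety of positive dimension over a number field $\Bbbk$, and $K_Y$ is its canonical class.
\begin{itemize}
\item \emph{The Bombieri--Lang conjecture.} If $Y$ is of general type, then $Y(\Bbbk)$ is not Zariski dense.
\item \emph{Vojta's conjecture} (\cite[Conjecture 3.4.3]{Vojta} with empty divisor). If $A$ is ample and $\epsilon>0$, then $h_{K_Y}\le\epsilon h_A+O(1)$ on $Y(\Bbbk)$ outside a proper closed subset.
\end{itemize}
The second implies the first. It is reported in \cite{report} that Alp\"oge announced proofs of both on 7 December 2026. We have not checked these proofs, and we keep both statements as hypotheses.

Under Bombieri--Lang, the bound $\SP(M)=\Omega(n^{4/7})$ was proved in \cite{AABL}. Shkredov and Solymosi \cite{SS} improved it to $\Omega(n^{3/5})$.

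\begin{maintheorem}\label{thm-vojta}
Assume Vojta's conjecture. For every $\epsilon>0$, every graph $G$ with $n$ edges satisfies $\SP(G)=\Omega_\epsilon(n^{3/4-\epsilon})$.
\end{maintheorem}

By \cite{ARS1}, the exponent $3/4$ cannot be raised above $4/5$ in this generality. For a large class of labelings no hypothesis is needed.

\begin{maintheorem}\label{thm-primes}
Label a graph with $n$ edges by distinct rationals. Suppose that for each nonzero element of $S\cup P$, at most $w$ primes divide its numerator or denominator. Then $\max\{|S|,|P|\}=\Omega(3^{-w}n^{3/4})$. In particular, $\max\{|S|,|P|\}\ge n^{3/4-o(1)}$ if the labels have numerators and denominators of size $n^{O(1)}$.
\end{maintheorem}

The labels behind Theorem~\ref{thm-upper} are of this last kind. For integer labels of polynomial size, the bound $n^{2/3-o(1)}$ appears in \cite[Corollary 3]{AABL}.

\subsection{Squares in sumsets}
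The link with squares is the identity $(a+b)^2-4ab=(a-b)^2$. The arguments of \cite{AABL,SS} apply the uniformity theorem of Caporaso, Harris and Mazur \cite{CHM} to exclude a complete bipartite graph. For the number of square sums between two $m$-element sets, the method of \cite{AABL} gives $O(m^{7/4})$. Using varieties of high dimension in place of curves, we reach the optimal exponent.

\begin{maintheorem}\label{thm-squares}
Assume the Bombieri--Lang conjecture, and let $\epsilon>0$. If $X,Y\subset\Q$ have at most $m$ elements each, then
\[
\#\{(x,y)\in X\times Y: x+y\text{ is a rational square}\}=O_\epsilon(m^{3/2+\epsilon}).
\]
\end{maintheorem}

The sets $X=Y=\{1,\dots,m\}$ have $\Omega(m^{3/2})$ such pairs.

\begin{maincoro}\label{coro-bl}
Assume the Bombieri--Lang conjecture, and let $\epsilon>0$.
\begin{enumerate}
\item Every graph $G$ with $n$ edges satisfies $\SP(G)=\Omega_\epsilon(n^{2/3-\epsilon})$.
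\item An arithmetic progression of $N$ distinct integers contains $O_\epsilon(N^{1/2+\epsilon})$ squares.
\end{enumerate}
\end{maincoro}

The second item is Rudin's conjecture \cite{Rudin} up to the factor $N^\epsilon$. Bombieri and Zannier \cite{BZ} proved the bound $N^{3/5+o(1)}$ unconditionally. A derivation of Rudin's conjecture from a different hypothesis, the $abc$ conjecture, was recently given in \cite{Kra}.

\subsection{Organization}
Sections~\ref{sec-upper} and~\ref{sec-primes} prove the unconditional Theorems~\ref{thm-upper} and~\ref{thm-primes}. Section~\ref{sec-var} shows how many copies of a rooted graph give rise to a variety with many rational points. We apply this to Theorem~\ref{thm-squares} in Section~\ref{sec-squares}, and to Theorem~\ref{thm-vojta} in Section~\ref{sec-vojta}. Section~\ref{sec-end} discusses what remains open.

\section{An upper bound for the sum-product of a matching}\label{sec-upper}

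Write $[N]=\{1,\dots,N\}$. Theorem~\ref{thm-upper} follows from the next proposition by taking $K=L=\lceil n^{1/7}\rceil$, discarding surplus edges and clearing denominators.

\begin{proposition}
Let $K,L$ be positive integers. The matching with $n=K^4L^3$ edges has a labeling by distinct rationals with at most $4K^4L^2$ sums and at most $K^3L^3$ products. The numerators and denominators of the labels are $n^{O(1)}$.
\end{proposition}

\begin{proof}
Index the edges by the pairs $(x,k)$, where $x=(x_0,x_1,x_2)\in[L]\times[KL]\times[K^2L]$ and $k\in[K]$. Put $f_x(T)=x_0T^2+2x_1T+x_2$. For positive integers $t,u$ to be chosen later, label the endpoints of $(x,k)$ by
\[
a=f_x(t)\,\frac{u+k}{t+k},\qquad b=-f_x(u)\,\frac{t+k}{u+k}.
\]
The product $ab=-f_x(t)f_x(u)$ depends only on $x$, so there are at most $K^3L^3$ products.

To count sums, write
\[
f_x(T)=x_0(T+k)^2+g(T),\qquad g(T)=2(x_1-kx_0)T+(x_2-k^2x_0).
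\]
The first term contributes $x_0(t+k)(u+k)$ to $a$ and its negative to $b$. Hence
\[
a+b=g(t)\,\frac{u+k}{t+k}-g(u)\,\frac{t+k}{u+k},
\]
which depends only on $k$, $x_1-kx_0$ and $x_2-k^2x_0$. These take at most $K$, $2KL$ and $2K^2L$ values, respectively.

It remains to make the labels distinct. We always have $a>0>b$. As a rational function of $t$ and $u$, the label $a$ determines $k$ (through its zero $u=-k$), and then it determines $x$. The same holds for $b$. So each of the fewer than $n^2$ possible coincidences between labels is the vanishing of a nonzero polynomial in $(t,u)$ of degree at most $4$. The product of these polynomials has degree less than $4n^2$, and so it is nonzero at some $(t,u)\in[4n^2]^2$.
\end{proof}

\begin{remark*}
The products correspond to the points of a box, and the sums to the lines with directions $(1,k,k^2)$. This is an integer version of Wenger's graph \cite{Wenger}; the incidence exponent $7/6$ also occurs in \cite{MSV}. In the limit $t\to0$, $u\to\infty$, the labels become proportional to $x_2/k$ and $-x_0k$, a variant of the construction in \cite{ARS1}. In that limit $x_1$ disappears, and the pairs are no longer disjoint.
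\end{remark*}

\section{Labels with few prime factors}\label{sec-primes}

Like the argument of Elekes \cite{Elekes}, the following proof uses the Szemer\'edi--Trotter theorem \cite{ST}: $N$ points and $N$ lines in the real plane have $O(N^{4/3})$ incidences.

\begin{proof}[Proof of Theorem~\ref{thm-primes}]
Let $m=\max\{|S|,|P|\}$. At most $2m$ edges have sum or product zero. Consider any other edge, with labels $a,b$, sum $s$ and product $p$. Factor $a=\alpha\xi$ with $\xi>0$ by prescribing, for each prime $\ell$,
\[
\big(v_\ell(\alpha),v_\ell(\xi)\big)=
\begin{cases}
(0,\ v_\ell(s))&\text{if }v_\ell(a)<v_\ell(b),\\
(v_\ell(p)/2,\ 0)&\text{if }v_\ell(a)=v_\ell(b),\\
(v_\ell(p),\ -v_\ell(s))&\text{if }v_\ell(a)>v_\ell(b).
\end{cases}
\]
In each case the two entries add up to $v_\ell(a)$. Given $s$, there are at most $3^w$ possibilities for $\xi$. Given $p$, there are at most $2\cdot3^w$ possibilities for $\alpha$.

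The point $(\xi^2,s\xi)$ lies on the line $y=\alpha x+p/\alpha$. The point determines $s$ and the line determines $p$, so different edges give different incidences. Therefore $n-2m=O((3^wm)^{4/3})$, as required. For the last assertion, recall that an integer of size $n^{O(1)}$ has $O(\log n/\log\log n)$ distinct prime factors.
\end{proof}

\section{Varieties attached to rooted graphs}\label{sec-var}

A \emph{model} of a variety or of a function field will always be smooth and projective. A pluricanonical form is \emph{regular} if it is regular on a model. We repeatedly use the following standard fact.
\begin{itemize}
\item[(B)] Let $f$ be a morphism from a model $Y$ to a projective variety with an ample divisor $A$. If the components of the geometric generic fiber of $f$ are points or are of general type, then $K_Y+tf^*A$ is big for large $t$.
\end{itemize}

\subsection{Canonical forms}
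A \emph{rooted graph} is a finite simple graph $\Gamma$ with oriented edges and an independent set of vertices called \emph{roots}. The other vertices are \emph{internal}. Assign to the roots distinct values $x_v$ in a field $\Bbbk$ of characteristic zero. Let $X_\Gamma$ be the $\Bbbk$-variety with coordinates $x_v$ ($v$ internal) and $z_e$ ($e$ an edge), defined by
\[
z_e^2=x_u-x_v\qquad\text{for each edge }e=(u,v).
\]
The right-hand sides are pairwise non-proportional polynomials of degree one, so $X_\Gamma$ is geometrically irreducible. Consider the canonical form
\[
\omega=\bigwedge_{v\text{ internal}}dx_v\Big/\prod_ez_e .
\]

\begin{lemma}\label{lem-forms}
Let $V_0$ be a set of internal vertices of $\Gamma$, and assume the following.
\begin{enumerate}[(a)]
\item Every subgraph with $j\ge2$ vertices has at most $2j-3$ edges.
\item If $U_1,\dots,U_r$ ($r\geq1$) are disjoint nonempty connected sets of internal vertices, then the number of edges leaving at least one $U_i$ is at least $2r+1$. It is at least $2r+2$ if some $U_i$ meets $V_0$.
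\end{enumerate}
Then $\omega$ is regular, and so is $x_v\omega^2$ for every $v\in V_0$.
\end{lemma}

\begin{proof}
Let $\nu$ be the order of vanishing along a prime divisor of a model, and put $n_e=\nu(z_e)$. Identify all roots to obtain a multigraph $\Gamma^*$, which is connected by (b). Let $\mathcal T$ be a spanning tree of $\Gamma^*$ of maximal weight for the weights $n_e$. Then
\[
\bigwedge_vdx_v=\pm\bigwedge_{e\in\mathcal T}d(z_e^2)=\pm\prod_{e\in\mathcal T}2z_e^2\cdot\bigwedge_{e\in\mathcal T}\frac{dz_e}{z_e}.
\]
If every $n_e$ is zero, then $\omega$ and all $x_v$ are regular along $\nu$. So assume that some $n_e\neq0$.

For $j\ge1$, let $E_j^+=\{e:n_e\ge j\}$ and $E_j^-=\{e:n_e\le-j\}$. Let $r_j$ be the number of components of $\Gamma^*\setminus E_j^-$ that do not contain the root. By maximality, $\mathcal T$ contains $r_j$ edges of $E_j^-$ and $\rk(E_j^+)$ edges of $E_j^+$, where $\rk$ denotes the size of a largest forest in $\Gamma^*$. A wedge of logarithmic differentials has at most a simple pole, so
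\begin{equation}\label{eq-levels}
\nu(\omega)+1\ \ge\ 2\sum_{e\in\mathcal T}n_e-\sum_en_e
=\sum_{j\ge1}\big(2\rk(E_j^+)-|E_j^+|\big)+\sum_{j\ge1}\big(|E_j^-|-2r_j\big).
\end{equation}

The root values are distinct constants, so no path in $E_j^+$ joins two roots. Thus $E_j^+$ has the same rank in $\Gamma$ as in $\Gamma^*$. By (a), it contributes at least $1$ to \eqref{eq-levels} if it is nonempty. By (b), so does each nonempty $E_j^-$. Hence $\nu(\omega)\ge0$.

Now let $v\in V_0$, and let $t$ be the number of $j\geq 1$ for which $E_j^-$ separates $v$ from the root. By (b), each of these $j$ contributes at least $2$, so $\nu(\omega)\ge t$. Some path joins $v$ to a root using only edges with $n_e\ge-t$, so $\nu(x_v)\ge-2t$. Hence $\nu(x_v\omega^2)\ge0$.
\end{proof}

Next we use the familiar fact that pluricanonical forms pass to the members of a covering family. Suppose that the root values are algebraically independent over $\Q$, except that one root may have the prescribed value $0$. Let $\Bbbk$ be the field they generate, and let $F\supset\Bbbk$ be finitely generated. Call a geometrically irreducible $F$-subvariety $W$ of $X_\Gamma$ \emph{generic} if the internal coordinates $x_v\in F(W)$ are algebraically independent over $\Bbbk$. They may well be dependent over $F$.

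\begin{lemma}\label{lem-restrict}
If $W$ is generic, then there is a nonzero rational canonical form $\omega_W$ on $W$ such that $g\,\omega_W^\mu$ is regular whenever $g\,\omega^\mu$ is regular on $X_\Gamma$.
\end{lemma}

\begin{proof}
The field $F(W)$ is generated by $F$ and $\Bbbk(X_\Gamma)$. Order a transcendence basis $t_1,\dots,t_q$ of $F/\Bbbk$ so that $t_1,\dots,t_r$ is a transcendence basis of $F(W)/\Bbbk(X_\Gamma)$. Define $\omega_W$ by
\[
\omega_W\wedge dt_1\wedge\dots\wedge dt_q=\omega\wedge dt_1\wedge\dots\wedge dt_r.
\]
Take a morphism $\mathcal W\to B$ between models of $F(W)$ and $F$ over $\Bbbk$. A regular form $g\,\omega^\mu$ pulls back to a regular section of a tensor power of $\Omega_{\mathcal W}$. Near the generic point of $B$, the $dt_i$ are regular and their wedge does not vanish. So $g\,\omega_W^\mu$ is regular on the generic fiber, which is a model of $W$.
\end{proof}

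\subsection{From many solutions to a generic subvariety}
Let $\Q^*$ be the ultrapower of $\Q$ with respect to a non-principal ultrafilter on the positive integers. The phrase ``almost all $n$''refers to this ultrafilter. If $L\subset\Q^*$ is a finitely generated field and $Y$ is a model of $L$ over $\Q$, then the inclusion is represented by a sequence of points $y_n\in Y(\Q)$. Any given proper closed subset of $Y$ misses $y_n$ for almost all $n$. In particular, $Y(\Q)$ is Zariski dense and $Y$ is geometrically irreducible.

A \emph{solution} is an assignment of rationals $x_v$ to all vertices of $\Gamma$ such that $x_u-x_v$ is a rational square for every edge $(u,v)$. We take $z_e$ to be the nonnegative square root. As before, one root may have the prescribed value $0$. Let $q$ be the number of remaining vertices. A family of solutions is \emph{$\Delta$-branching} if it is generated by choosing the $q$ values one at a time, in a fixed order, with at least $\Delta$ options at every step.

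\begin{lemma}\label{lem-extract}
For each $n$, let a $\Delta_n$-branching family of solutions be given, in which the roots take at most $R_n$ tuples of values. Suppose that $\Delta_n^q/R_n\to\infty$, and let $\Sigma$ be the ultraproduct of the families. Then there are a finitely generated field $F\subset\Q^*$ and a generic $F$-subvariety $W\subset X_\Gamma$ of positive dimension with the following properties.
\begin{enumerate}[(i)]
\item $F$ lies in the field generated by finitely many points of $\Sigma$.
\item For every $N$ there are points $P_1,\dots,P_N\in\Sigma\cap W$ such that $(P_1,\dots,P_N)$ is a generic point of $W^N$ over $F$. In particular, $F(W^N)$ embeds in $\Q^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction on the number of variables, a nonzero polynomial of degree $D<\Delta$ in the $q$ values is nonzero on at least $(\Delta-D)^q$ members of a $\Delta$-branching family. Enumerate the nonzero polynomials over $\Q$. Let $\Phi_n$ be the product of an initial segment whose length tends to infinity slowly enough that $\deg\Phi_n\le\Delta_n/2$. By the pigeonhole principle, the $n$th family contains a set $\Sigma'_n$ of at least $(\Delta_n/2)^q/R_n$ solutions that have the same root values and satisfy $\Phi_n\ne0$.

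The ultraproduct $\Sigma'$ of these sets is infinite. Its points have common root values, and the $q$ values of each point are algebraically independent over $\Q$. Let $W$ be a component of positive dimension of the Zariski closure of $\Sigma'$ over $\Q^*$. Since $\Sigma'\cap W$ is dense in $W$, the variety $W$ is geometrically irreducible.

The ideal of $W$ is generated in some bounded degree. In that degree it is defined by the linear conditions of vanishing at finitely many points of $\Sigma'\cap W$. Let $F$ be the field generated by these points, including their root values. This gives (i).

For (ii), choose $P_i\in\Sigma'\cap W$ outside all proper subvarieties of $W$ defined over $F(P_1,\dots,P_{i-1})$. There are countably many such subvarieties, and any finite number of them can be avoided. So $P_i$ exists by the countable saturation of ultraproducts. Finally, $W$ is generic because the $q$ values of $P_1$ are algebraically independent over $\Q$.
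\end{proof}

The passage to fibered powers comes from \cite{CHM} and, in higher dimension, from Abramovich and Voloch \cite{AV}. We need the following theorem.

\begin{theorem}[Abramovich {\cite[Theorem 0.1]{Abr}}]\label{thm-abr}
Given a smooth family of positive-dimensional complex varieties of general type over an irreducible base, some fibered power admits a dominant rational map to a positive-dimensional variety of general type.
\end{theorem}

\begin{lemma}\label{lem-notgt}
Under the Bombieri--Lang conjecture, the variety $W$ of Lemma~\ref{lem-extract} is not of general type.
\end{lemma}

\begin{proof}
Suppose it is, and spread a model of $W$ out to a smooth family over a $\Q$-variety with function field $F$. By Theorem~\ref{thm-abr}, for some $N$ a $\Q$-model of $F(W^N)$ dominates a positive-dimensional variety of general type. By specialization, we may assume that this variety and the map are defined over a number field $\Bbbk'$. Since $F(W^N)\subset\Q^*$, the rational points of the source are dense. So the $\Bbbk'$-points of the target are dense, a contradiction.
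\end{proof}

\section{Squares in sumsets}\label{sec-squares}

\begin{proof}[Proof of Theorem~\ref{thm-squares}]
Replace $Y$ by $-Y$, and join $x\in X$ to $y\in Y$ when $x-y$ is a square. Suppose that for arbitrarily large $m$ there is such a bipartite graph with $e\ge m^{3/2+\epsilon}$ edges.

We begin with a cleaning argument that is standard in extremal graph theory (cf.\ \cite{GJLX}). Let $Q$ be the number of tuples $(x,x',y,y')$ in which both $x$ and $x'$ are adjacent to both $y$ and $y'$, repetitions allowed. Let $p_1$ and $p_2$ count the analogous triples $(x,x',y)$ and $(x,y,y')$. By Cauchy--Schwarz, $p_i\ge e^2/m$ and $Q\ge p_i^2/m^2$. Hence $p_i\le Q/(4\Delta)$, where
\[
\Delta=e^2/(4m^3)\ge m^{2\epsilon}/4.
\]
Call a \emph{class} the set of tuples with three given coordinates. There are at most $2p_1+2p_2\le Q/\Delta$ nonempty classes. As long as some class has a positive number of remaining tuples that is less than $\Delta$, delete those tuples. Fewer than $Q$ tuples are deleted in all. We are left with a nonempty family in which any one coordinate of any member can be rechosen in at least $\Delta$ ways.

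Fix an integer $k\ge1/\epsilon$. Let $\Gamma$ consist of layers $L_0,\dots,L_{k+1}$ of two vertices each, with consecutive layers completely joined. Orient the edges from even layers to odd layers, and let $L_0\cup L_{k+1}$ be the roots. Start from any member of the family, and rechoose its coordinates in the cyclic order $x,x',y,y',x,x',\dots$. Record the successive new values as the values on $L_0,L_1,\dots,L_{k+1}$. This produces a $\Delta$-branching family of solutions with $q=2k+4$ and at most $m^4$ tuples of root values. Since $\Delta^{2k+4}/m^4\to\infty$, Lemma~\ref{lem-extract} gives a generic subvariety $W$.

We check the hypotheses of Lemma~\ref{lem-forms}, taking $V_0$ to be the set of all internal vertices. When the vertices are ordered by layers, each has at most two earlier neighbors. This gives (a). Internal vertices have degree $4$, so by (a) at least $4$ edges leave any nonempty set of them. Apply this to $U_1,\dots,U_r$ and to their union. Every edge leaving some $U_i$ is then counted exactly twice, so there are at least $(4r+4)/2$ such edges. This gives (b).

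By Lemmas~\ref{lem-forms} and~\ref{lem-restrict}, $\omega_W^2$ and all the forms $x_v\omega_W^2$ are regular. The functions $x_v$ define a finite map on $W$, so $W$ is of general type. This contradicts Lemma~\ref{lem-notgt}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro-bl}]
For the first item, take $X=\{s^2:s\in S\}$ and $Y=\{-4p:p\in P\}$. Each edge gives a pair with a square sum, and each pair comes from at most two edges.

For the second, take $X=\{a+di:i\in[2N]\}$ and $Y=\{-di:i\in[N]\}$. Every square among $a+d,\dots,a+Nd$ has $N$ representations as $x+y$.
\end{proof}

\section{A lower bound from Vojta's conjecture}\label{sec-vojta}

Throughout this section we assume Vojta's conjecture. Given a labeling with $\max\{|S|,|P|\}=m$, let $\cG$ be the bipartite graph with parts
\[
X=\{s^2:s\in S\setminus\{0\}\},\qquad Y=\{4p:p\in P\setminus\{0\}\},
\]
in which $x$ and $y$ are adjacent when $x-y$ is a square. If the labeled graph has $n$ edges, then $\cG$ has at least $(n-2m)/2$ edges. So it suffices to show that $\cG$ has $O_\epsilon(m^{4/3+\epsilon})$ edges.

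We will gain over Theorem~\ref{thm-squares} because the elements of $X$ are themselves squares. As a result, the common neighbors of two elements of $Y$ come from points on an elliptic curve. Vojta's conjecture restricts such points when their height is comparable to that of the curve, so we first make all heights comparable.

\subsection{Passing to a single scale}
Let $h$ be the logarithmic height on $\Q$. For vertices $w,w'$ of $\cG$, put $\dist(w,w')=1+h(w/w')$. This satisfies the triangle inequality. The \emph{length} of an edge is the value of $\dist$ at its endpoints. The next lemma is a case of the height uniformity studied by Ih \cite{Ih}.

\begin{lemma}\label{lem-star}
There is an absolute constant $C_0\ge1$ such that, whenever $w_1,\dots,w_6$ are distinct neighbors of a vertex $w$,
\[
\dist(w,w_1)\le C_0\max_i\dist(w_i,w_1).
\]
\end{lemma}

\begin{proof}
Put $u=w/w_1$ and $\lambda_i=w_i/w_1$. Then $\prod_{i=1}^6(u-\lambda_i)$ is a square, so $u$ gives a rational point on a curve of genus $2$. We show that $h(u)=O(1+\max_i h(\lambda_i))$ for all such points, by Noetherian induction on the space of tuples $\lambda$ with distinct entries.

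Let $B$ be an irreducible closed subset of this space. We may assume that its rational points are dense. Take a model $Z$ of the total space of the family over $B$, with a morphism to a projective closure of $B$, and let $A$ be ample on $Z$. By (B), outside a proper closed subset we have
\[
h_A\le Ch_{K_Z}+O\big(1+\max_i h(\lambda_i)\big)
\]
for some constant $C>0$. Vojta's conjecture with $\epsilon=1/(2C)$ now gives the desired bound outside a proper closed subset $Z'\subset Z$. On $Z'$, the coordinate $u$ satisfies a nonzero polynomial equation with coefficients in the coordinate ring of $B$. This gives the bound on $Z'$ as well, except over a proper closed subset of $B$. The induction hypothesis covers that subset.
\end{proof}

\begin{lemma}\label{lem-scale}
If $\cG$ has $M\geq2$ vertices and $dM>0$ edges, then for some $H\geq1$ it has a subgraph of minimum degree at least $cd/\log^2M-5$ whose edge lengths all lie in $[H,2H)$. Here $c>0$ is an absolute constant.
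\end{lemma}

\begin{proof}
Give an edge \emph{level} $j$ if its length lies in $[2^j,2^{j+1})$. Choose an integer $J=O(\log M)$ with $2^J>2C_0M$. Keep only the edges whose levels lie in the most popular residue class modulo $J$. At least $dM/J$ edges remain.

Fix a level $j$ in this class. Call the components formed by the edges of lower level \emph{blocks}. Two distinct vertices of a block are at distance less than $M2^{j-J+1}<2^j/C_0$. So every edge of level $j$ joins two different blocks. Moreover, by Lemma~\ref{lem-star}, the edges of level $j$ join any given vertex to at most five vertices of any given block.

In each component formed by the edges of level at most $j$, select a largest block, and call the vertices of the other blocks \emph{$j$-small}. Let $n_j$ be the number of $j$-small vertices. Every edge of level $j$ has a $j$-small endpoint, and at most $5n_j$ of these edges have only one.

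When a vertex is $j$-small, its component at least doubles in size at level $j$. Hence $\sum_jn_j\le M\log_2M$. So for some $j$ with $n_j>0$, the $j$-small vertices span at least $n_j\big(d/(J\log_2M)-5\big)$ edges of level $j$. These edges contain a subgraph of the required minimum degree.
\end{proof}

\subsection{Positivity on fibered powers}
The following lemma combines two known theorems, along the lines of \cite{Abr}. A divisor is \emph{$\Q$-effective} if a positive multiple of it is linearly equivalent to an effective divisor. We suppress pullbacks from the notation.

\begin{lemma}\label{lem-positive}
Let $Z\to B$ be a surjective morphism of smooth projective varieties in characteristic zero. Suppose that its generic fiber is geometrically irreducible and carries a nonzero regular pluricanonical form. Let $Z_N\to B$ be a model of the main component of the $N$th fibered power. If $A$ is ample on $B$ and $\delta>0$, then $K_{Z_N}+\delta NA$ is $\Q$-effective for all large $N$.
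\end{lemma}

\begin{proof}
We may work over $\mathbb C$, and assume that the fibers have positive dimension. We use the weak semistable reduction theorem of Abramovich and Karu \cite[Theorem 0.3 and \S6]{AK}. It gives a generically finite morphism $B'\to B$, with $B'$ smooth and projective, and a flat projective family $f:Z'\to B'$ birational to the pullback of $Z$, such that every fibered power $Z'_N$ is Gorenstein with canonical singularities. The relative canonical class of $Z'_N$ is the sum of the $N$ pullbacks of $K_{Z'/B'}$.

By Viehweg's theorem \cite[Theorem III]{Vie}, the sheaves $f_*\omega_{Z'/B'}^\mu$ are weakly positive, and by hypothesis one of them is nonzero. Since $f$ is flat and $A$ is big on $B'$, it follows that $K_{Z'/B'}+\frac\delta2A$ is $\Q$-effective. Adding the $N$ pullbacks, we find that $K_{Z'_N}+(\frac\delta2N+c)A$ is $\Q$-effective, with $c$ independent of $N$. As the singularities are canonical, the same holds on a resolution $\widetilde Z$ of $Z'_N$ that admits a generically finite morphism $g:\widetilde Z\to Z_N$.

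Let $D$ be an effective divisor on $B$ outside of which $B'\to B$ is finite \'etale. Write $K_{\widetilde Z}=g^*K_{Z_N}+R$, where $R$ is the ramification divisor. The divisor $g_*R$ is supported over $D$, and its coefficients are at most $\deg g$. Pushing forward by $g$ therefore shows that $K_{Z_N}+D+(\frac\delta2N+c)A$ is $\Q$-effective. For large $N$, the divisor $(\frac\delta2N-c)A-D$ is ample, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-vojta}}
Suppose that along a sequence of labelings, indexed by $n$, we have $m\to\infty$ while $\cG$ has at least $m^{4/3+\epsilon}$ edges. By Lemma~\ref{lem-scale}, we may pass to a subgraph of minimum degree at least $\Delta+5$, where $\Delta=m^{1/3+\epsilon/2}$, whose edge lengths all lie in $[H,2H)$. Only finitely many rationals have height below a given bound, so $H\to\infty$. Dividing all values by a square, we may assume that $1\in X$ is a vertex of this subgraph.

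\smallskip\noindent\textbf{The rooted graph.}
Fix an integer $k\ge1/\epsilon$. Let $T$ be a tree with $k$ non-leaf vertices, all of degree $4$. It has $2k+2$ leaves and $3k+1$ edges. Form $\Gamma$ by subdividing each edge of $T$ once and joining all the subdividing vertices to a new vertex $o$. Orient the edges away from the subdividing vertices. The roots are the leaves of $T$ and the vertex $o$, and we prescribe $x_o=0$.

We generate solutions by mapping the subdivided tree into our subgraph one vertex at a time. The vertices of $T$ go to $Y$, and the subdividing vertices go to $X$. The first vertex is a vertex of $T$, and it goes to a neighbor of $1$. We require that
\begin{equation}\label{eq-far}
\dist(x_v,x_{v'})\ge H/C_0\qquad\text{for every edge $vv'$ of $T$}.
\end{equation}
By Lemma~\ref{lem-star}, this excludes at most five options at each step. The equations at $o$ hold because $X$ consists of squares. We obtain a $\Delta$-branching family with $q=6k+3$, in which every coordinate has height $O_k(H)$. Since $\Delta^{6k+3}/m^{2k+2}\to\infty$, Lemma~\ref{lem-extract} provides a field $F$ and a generic subvariety $W$.

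Next we check the hypotheses of Lemma~\ref{lem-forms}. Condition (a) holds because $\Gamma$ is a tree with one additional vertex. The internal vertices span a forest and have degree at least $3$. So a connected set $U$ of internal vertices is left by
\[
2+\sum_{v\in U}(\deg v-2)\ \ge\ 3+\sum_{v\in U}(\deg v-3)
\]
edges. At most $r-1$ edges run between $r$ disjoint such sets. Thus (b) holds, with $V_0$ the set of non-leaf vertices of $T$. If we delete one subdividing vertex from $\Gamma$, the internal degrees are still at least $3$, so (a) and (b) hold with $V_0=\emptyset$.

Let $w$ subdivide the edge $vv'$ of $T$, and write $x=x_w$, $y=x_v$, $y'=x_{v'}$. The coordinates attached to $w$ describe the curve
\[
E_w:\qquad z_0^2=x,\quad z_1^2=x-y,\quad z_2^2=x-y'.
\]
It has genus one, with regular differential $\theta=dx/(z_0z_1z_2)$, and it is isogenous to the curve $z^2=x(x-y)(x-y')$. Call $w$ \emph{free} if $x_w\in F(W)$ is transcendental over the field generated by $F$ and all the other coordinates $x_u$. We derive a contradiction in each of two cases.

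\smallskip\noindent\textbf{Case 1: no vertex is free.}
Let $f$ be the map $(x_v)_{v\in V_0}$ from a model of $W$ to projective space, and let $A$ be a hyperplane. Each component of the geometric generic fiber of $f$ is birational to a subvariety of $\prod_wE_w$.

Since $W$ is generic and $T$ is a tree, the ratios $y/y'$ for the different $w$ are algebraically independent over $\Q$. Hence so are the $j$-invariants of the curves $E_w$, and these curves are pairwise non-isogenous. Every abelian subvariety of their product is therefore a product of some of the factors. As no $w$ is free, our subvariety is not invariant under translation by any nonzero abelian subvariety. By Ueno's theorem \cite[Theorem 10.9]{Ueno}, it is a point or is of general type.

By (B), $K_W+tf^*A$ is big for some $t$. By Lemmas~\ref{lem-forms} and~\ref{lem-restrict}, $2K_W-f^*A$ is effective. Hence $(1+2t)K_W$ is big, contradicting Lemma~\ref{lem-notgt}.

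\smallskip\noindent\textbf{Case 2: some vertex $w$ is free.}
Let $W_0$ be the closure of the image of $W$ in $X_{\Gamma-w}$. It is generic, so by Lemmas~\ref{lem-forms} and~\ref{lem-restrict} it carries a nonzero regular canonical form. Since $w$ is free, $F(W)$ is the function field of $E_w$ over $F(W_0)$.

Fix a $\Q$-model $B$ of $F$ and an effective ample divisor $A$ on it. By Lemma~\ref{lem-extract}(i), the points $b_n\in B(\Q)$ that represent $F\subset\Q^*$ satisfy $h_A(b_n)\le C_1H$ for almost all $n$, for some constant $C_1\geq1$. Fix a positive rational $\delta<1/(4C_0C_1)$.

Take $\Q$-models $\widehat Z\to Z\to B$ of the fields $F(W^N)\supset F(W_0^N)\supset F$. We use the subscript $i$ for the $i$th factor, and we may assume that the maps $\phi_i=(y_i:y_i')$ from $\widehat Z$ to $\PP^1$ are morphisms. By Lemma~\ref{lem-positive}, we can fix $N$ so that $Z$ has a nonzero pluricanonical form $\eta$, of some even weight $\mu$, whose poles are bounded by $\mu\delta NA$. We claim that
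\begin{equation}\label{eq-key}
K_{\widehat Z}+\delta NA-\frac12\sum_{i=1}^N\phi_i^*\mathcal O(1)\quad\text{is $\Q$-effective.}
\end{equation}
It suffices to show that, for every choice of $g_i\in\{y_i,y_i'\}$, the pluricanonical form
\[
\eta\cdot\prod_{i=1}^N(g_i\theta_i^2)^{\mu/2}
\]
on $\widehat Z$ has poles bounded by $\mu\delta NA$.

Let $\nu$ be the order along a prime divisor of $\widehat Z$. If this divisor dominates $Z$, the bound holds because $\theta_1\wedge\dots\wedge\theta_N$ is regular on the generic fiber of $\widehat Z\to Z$. Suppose it does not. In each factor, let $\zeta$ be one of $z_0,z_1,z_2$ with the largest value of $\nu$. Modulo differentials from $Z$,
\[
\theta=\frac{2\zeta^2}{z_0z_1z_2}\cdot\frac{d\zeta}\zeta,
\qquad\text{and}\qquad
\nu\Big(\frac{\zeta^2}{z_0z_1z_2}\Big)\ge-\min_j\nu(z_j)\ge-\tfrac12\min\{\nu(y),\nu(y')\},
\]
where the last step uses $y=z_0^2-z_1^2$ and $y'=z_0^2-z_2^2$. So the factor $g_i$ cancels any pole of the squared coefficient of $d\zeta_i/\zeta_i$.

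It remains to consider $\sigma\wedge\bigwedge_id\zeta_i/\zeta_i$, where $\sigma$ is a local generator of the canonical sheaf of $Z$. The divisor does not dominate $Z$, so $\sigma$ restricts to zero on it. Hence $\sigma=d\pi\wedge\alpha+\pi\beta$, where $\pi$ is a local equation of the divisor and $\alpha,\beta$ are regular. Each $d\zeta_i/\zeta_i$ is an integer multiple of $d\pi/\pi$ plus a regular form, so the wedge is regular along $\nu$. This proves \eqref{eq-key}.

By Lemma~\ref{lem-extract}(ii), the inclusion $F(W^N)\subset\Q^*$ is represented by points $Q_n\in\widehat Z(\Q)$ lying over $b_n$. With respect to a fixed ample divisor they have height $O(H)$, where the constant may depend on $N$. They avoid any given proper closed subset for almost all $n$. Vojta's conjecture, applied with a small enough parameter, gives
\[
h_{K_{\widehat Z}}(Q_n)\le \frac{H}{8C_0}+O(1)
\]
for almost all $n$. Now take heights in \eqref{eq-key} and use \eqref{eq-far}. For almost all $n$,
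\[
\frac N2\Big(\frac H{C_0}-1\Big)\le h_{K_{\widehat Z}}(Q_n)+\delta N\,h_A(b_n)+O(1)\le\frac H{8C_0}+\frac{NH}{4C_0}+O(1).
\]
This is impossible, since $H\to\infty$. The proof of Theorem~\ref{thm-vojta} is complete. \qed

\section{Concluding remarks and open problems}\label{sec-end}

We have not determined the exponent of $\SP(M)$. Our results give
\[
n^{3/4-o(1)}\le\SP(M)\le O(n^{6/7}),
\]
where the lower bound assumes Vojta's conjecture unless the labels are restricted as in Theorem~\ref{thm-primes}. We suspect that $6/7$ is the correct exponent. Our lower bounds never use the disjointness of the edges, and by \cite{ARS1} any proof of an exponent above $4/5$ must use it.

For general graphs with $n$ edges, the natural target is $n^{4/5-o(1)}$. Replacing degree $4$ by degree $3$ in the tree $T$ makes the counting in Section~\ref{sec-vojta} match this exponent. The form $\omega$ is then still regular. However, we lose the forms $x_v\omega^2$ needed in Case~1, and the regular form on $W_0$ needed in Case~2. We do not know how to replace them.

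Finally, it would be very interesting to have a direct unconditional proof that $\SP(M)\ge n^{1/2+c}$ for some $c>0$.

\end{document}
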